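# Quantum Streaming Complexity of Frequency Moments and Priority Queues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multi-player information cost arguments give nearly tight classical space bounds for checking priority queues and for estimating frequency moments. We study both problems when the memory is quantum.

For $k>2$, estimating the moment $F_k$ of a stream over $n$ items takes $\tilde\Theta(n^{1-2/k})$ classical bits, whether the order is adversarial or random. We show that in random order the one-pass quantum complexity is $\tilde\Theta(n^{1-5/(2k)})$ for $k>5/2$, and polylogarithmic for $k\le5/2$. Quantum memory therefore gives an exponential saving for every $2<k\le 5/2$. In adversarial order, we show that $\tilde\Omega(n^{1-2/k})$ qubits are necessary for one pass, even though the usual hard instances become easier.

For checking $N$ priority queue operations in $p$ passes, we show that the quantum complexity is $\tilde\Theta(1+\sqrt N/p^2)$. This improves the lower bound $\Omega(\sqrt N/p^3)$ of Nayak and Touchette, and beats the classical limit $\Omega(\sqrt N/p)$.

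## 1 Introduction

A device with a small memory can learn a lot by watching a long sequence of operations. Blum et al. [BEGKN] used such a device to check data structures, and Alon, Matias and Szegedy [AMS] used it to compute statistics. We consider one central problem from each line of work.

**Definition 1 (PQ).** Let $w$ be a sequence of $N$ letters $\mathtt{ins}(a),\mathtt{ext}(a)$, with $0\le a\le U$, acting on an initially empty multiset. Then $w\in\mathrm{PQ}(U)$ if each extraction removes a current maximum and the final multiset is empty.

**Definition 2 (Frequency moments).** For $w\in[n]^N$, let $f_i$ be the number of occurrences of item $i$. For $X\subseteq[n]$, let $F_k(X)=\sum_{i\in X}f_i^k$. We write $F_k=F_k([n])$.

Classically, PQ can be checked in one pass with space $\tilde O(\sqrt N)$ [CCKM], and $p$ passes require space $\Omega(\sqrt N/p)$ [CCKM, JN]. The same holds for the language Dyck(2) of well-formed expressions with two types of parentheses [MMN]. François and Magniez [FM] went on to study timestamps and reverse passes, and showed that the order in which the operations are read can change the complexity exponentially.

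For $k>2$, the classical complexity of $F_k$ is $\tilde\Theta(n^{1-2/k})$ [BJKS, CKS, IW], and here a random order does not help. After a first bound of $\tilde\Omega(n^{1-5/(2k)})$ in [AMOP], Lovett and Zhang [LZ] proved $\tilde\Omega(n^{1-2/k})$ for random order. (Their instances use a larger alphabet, which can be reduced modulo $n$.)

All these lower bounds follow one method. The stream is split among many players, a direct sum shows that little information is carried about one coordinate, and a cut-and-paste argument concludes. The known quantum versions of the last step are lossy, and this has left two gaps.

First, Jain, Radhakrishnan and Sen [JRS] proved a quantum bound of $\Omega(n/r^2)$ for disjointness with $r$ rounds. For $m$ players who speak once, this amounts to $n/m^3$ per message, against $n/m^2$ classically, and corresponds to the exponent $1-3/k$. Quantum savings for frequency moments were obtained by Montanaro [Mon] and by Hamoudi and Magniez [HM], who achieve space $\tilde O(n^{1-2/k}/p^2)$. These savings require many passes. To our knowledge, neither a polynomial saving nor a matching lower bound was known for one pass.

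Second, the quantum lower bound of Nayak and Touchette [NT] for Dyck(2), and hence for PQ, is only $\Omega(\sqrt N/p^3)$.

We close both gaps. Our main result is that one pass can give an exponential saving.

**Theorem 3.** *Fix a real $k>2$, and let $\kappa=\max(0,1-\frac5{2k})$. For streams in random order:*

1. *There is a one-pass quantum algorithm that outputs $(1\pm\varepsilon)F_k$ with probability at least $0.99$, using space $n^\kappa\cdot\mathrm{poly}(\log(nN),1/\varepsilon)$.*
2. *Every one-pass quantum algorithm that approximates $F_k$ within a factor $2$ with probability $2/3$ uses space $\Omega(n^{1-5/(2k)}/\sqrt{\log n})$, already for $N=n$.*

For example, $F_{5/2}$ needs $\tilde\Omega(n^{1/5})$ bits but only polylogarithmically many qubits. Kallaugher, Parekh and Voronova [KPV] gave an exponential advantage for maximum directed cut in adversarial order. In random order, exponential advantages were found recently by Bouland, Ding and Jain [BDJ] for search problems about codes, and by Voronova [Vor] for a variant of Hidden Matching.

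Our algorithm (Section 4) gives each item a three-level system. Each occurrence adds a small amplitude, which leaks away unless further occurrences come soon. The amplitudes of a frequent item add up coherently. Almost all other systems stay in their ground state, so the whole state can be compressed. The protection against leakage is a chained quantum Zeno effect, in the spirit of [HRBPK]. Accumulating one small rotation per sample also appears in [AD].

Our second result shows that an assumption on the order is needed.

**Theorem 4.** *Fix $k>2$. Every one-pass quantum algorithm that approximates $F_k$ within a factor $2$ with probability $2/3$ on all streams in $[n]^n$ uses space $\Omega(n^{1-2/k}/\log^4n)$.*

The usual reduction from disjointness cannot prove this, because we show that $n/m^3$ is essentially the right answer there (Proposition 13). In Section 3 we instead space the occurrences of a frequent item irregularly, at all scales at once. That irregularity destroys a coherent speed-up is familiar from faulty search [RS] and from noisy metrology [DKG]. As in those works, we exploit the freedom to choose purifications.

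Our last result (Section 5) gives the trade-off for priority queues.

**Theorem 5.** *$\mathrm{PQ}(U)$ can be recognized with error $1/3$ in $p$ passes with $(1+\sqrt N/p^2)\,\mathrm{polylog}(N,U)$ qubits. Conversely, for even $N$, recognizing $\mathrm{PQ}(N)$ or Dyck(2) with error $1/3$ in $p$ passes requires $\Omega(\sqrt N/p^2)$ qubits.*

We leave open the multi-pass quantum complexity of $F_k$, and whether the lower bound of Theorem 5 survives timestamps.

## 2 Preliminaries

**Definition 6 (Quantum streaming algorithm).** An algorithm with space $s$ has a memory $M$ of $s$ qubits in a fixed initial state. At each letter it applies to $M$ a quantum channel that depends on the letter, its position and the pass. It outputs the result of a final measurement. All passes go from left to right, and $N$ is known in advance.

We measure space only. Classical memory and stored random bits count towards $s$. In *random order*, an arbitrary stream is permuted uniformly at random, and success probabilities include this permutation. The notations $\tilde O,\tilde\Omega,\tilde\Theta$ hide polylogarithmic factors. Logarithms are in base $2$.

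We write $\mathrm H$, $\mathrm I$ and $\mathrm D$ for the quantum entropy, mutual information and relative entropy. The Bures distance is $\mathrm b(\rho,\sigma)=(2-2\|\sqrt\rho\sqrt\sigma\|_1)^{1/2}$. We use the chain rule, strong subadditivity, the gentle measurement lemma, and the following standard facts [Wil].

**Proposition 7.**

1. *Channels increase neither $\mathrm b$ nor $\mathrm D$, and $\mathrm b(\rho,\sigma)^2\le\mathrm D(\rho\|\sigma)$.*
2. *(Uhlmann.) If $\phi,\phi'$ purify $\rho,\sigma$ with the same purifying system, then some unitary $U$ on that system satisfies $\|U\phi-\phi'\|=\mathrm b(\rho,\sigma)$.*
3. *Let $M$ have $s$ qubits. Then $|\mathrm H(M|R)|\le s$ for every system $R$. If $X_1,X_2,\dots$ are independent classical variables, then $\sum_u\mathrm I(X_u:M)\le s$.*

## 3 Lower bounds for $F_k$

We first turn a streaming algorithm into a protocol in which each player holds one bit. We then bound the information cost of such protocols, for two input distributions.

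### 3.1 From streaming algorithms to one-way protocols

In a *one-way protocol*, player $j\in[m]$ holds a bit $x_j$. It applies to the message one of two channels, selected by $x_j$, and forwards the result. The first player receives a fixed state. The last message is measured to accept or reject.

Let $\rho_l(x)$ be the message sent by player $l$, and let $e_j$ be the input whose only $1$ is at $j$. For $j\le l$ put $\delta_{j,l}=\mathrm b(\rho_l(e_j),\rho_l(0))$. We use an *information cost* that accounts for how long the trace of a single $1$ survives:
$$\mathcal I=\sum_{j\le l<m}\delta_{j,l}^2+m\sum_{j\le m}\delta_{j,m}^2 .$$
The *advantage* on a distribution is the absolute difference between the acceptance probabilities on that distribution and on the input $0$.

Our hard instances have length $n$ and a parameter $1\le\mu\le n$. As in [LZ], the players receive random intervals.

> **Needle$(n,\mu)$**
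> - Choose $z\in[n]$ uniformly.
> - Mark each position independently with probability $\mu/n$. Let $u_1<\dots<u_m$ be the marks, and let $u_{m+1}=n+1$.
> - Given $x\in\{0,1\}^m$, put $z$ at each position $u_j$ with $x_j=1$. All other letters are independent and uniform.

Once $z$ and the marks are fixed, a one-pass algorithm defines a protocol. Player $j$ generates the letters in positions $[u_j,u_{j+1})$ and feeds them to the algorithm. The initial message is the memory after $u_1-1$ uniform letters.

**Lemma 8.** *If the algorithm has space $s$, then $\mathbb E\,\mathcal I\le3\mu^2s/n$, where the expectation is over $z$ and the marks.*

*Proof.* Let $\sigma_v$ be the state of $M$ after $v$ uniform letters, and let $\sigma_v^{u,z}$ be this state conditioned on $w[u]=z$. Put $c(u,v)=\mathbb E_z\,\mathrm b(\sigma^{u,z}_v,\sigma_v)^2$. By Proposition 7,
$$\sum_{u\le v}c(u,v)\le\sum_{u\le v}\mathrm I(w[u]:M)\le s.$$

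The first sum in $\mathcal I$ has one term for each pair of marks $u<u'$. Its expectation is $(\mu/n)^2\sum_{u<u'}c(u,u'-1)\le\mu^2s/n$. Given that $u$ is marked, the expectation of $m$ is at most $1+\mu$. So the second term of $\mathcal I$ has expectation at most $(\mu/n)(1+\mu)s\le2\mu^2s/n$. ∎

We now define the *irregular distribution* on $\{0,1\}^m$. Let $B=\lfloor\log m\rfloor$. Draw independent $a_1,a_2,\ldots\in\{0,\dots,B\}$ with $\Pr(a_r\ge b)=2^{-b}$ for $0\le b\le B$. Set $j_1=1$ and $j_{r+1}=j_r+2^{a_r}$. The ones of $x$ are at the positions $j_r\le m$. The expected gap between them is $B/2+1$.

The next two lemmas, stated for large $m$, are proved in Section 3.2.

**Lemma 9.** *Advantage $1/5$ on the irregular distribution requires $\mathcal I=\Omega(1/\log^2m)$.*

**Lemma 10.** *Advantage $1/5$ on the uniform distribution requires $\mathcal I=\Omega(1/\sqrt{m\log m})$.*

*Proof of Theorem 3(2) and Theorem 4.* For $x=0$, each frequency is binomial with mean $1$. Hence there is a constant $c=c(k)$ such that $F_k\le cn$ with probability at least $0.99$. If $x$ has at least $h=\lceil(5cn)^{1/k}\rceil$ ones, then $F_k\ge5cn$. We accept when the estimate exceeds $2cn$.

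For Theorem 3(2), take $\mu=4h$ and $x$ uniform. Given $z$, the letters are independent and identically distributed. So the stream is in random order given its multiset, and the same holds for $x=0$. For Theorem 4, take $\mu=400h\log n$ and $x$ irregular.

In both cases, $m\in[\mu/2,2\mu]$ with probability $1-o(1)$. Also, $x$ has at least $h$ ones with probability at least $0.99$ for large $n$. This follows from the Chernoff bound in the first case, and from Markov's inequality for the sum of $h$ gaps in the second.

The expected advantage is therefore at least $0.3$. So the advantage is at least $1/5$ with probability at least $0.1$ over $z$ and the marks. By Lemmas 8–10, $\mu^2s/n$ is $\Omega(1/\sqrt{\mu\log\mu})$ in the first case and $\Omega(1/\log^2\mu)$ in the second. Substituting $\mu$ gives both bounds. ∎

### 3.2 Information cost lower bounds

We purify the protocol. Player $j$ applies a unitary $V_j^{x_j}$ to $M$ and a fresh register $E_j$. A register $E_0$ purifies the initial message. Let $\psi$ be the initial state of all registers, and put
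$$W_l=V_l^0\cdots V_1^0,\qquad G_j=W_j^*V_j^1W_{j-1}.$$
Let $G^x$ be the operator that applies the $G_j$ with $x_j=1$, in increasing order of $j$. The final state on input $x$ is $W_mG^x\psi$.

Let $\mathcal A_l$ be the $*$-algebra of operators $W_l^*AW_l$, where $A$ acts on $E_0\cdots E_l$. Later players do not touch these registers. Hence $\mathcal A_l\subseteq\mathcal A_{l+1}$, and $\mathcal A_l$ commutes with $G_j$ for every $j>l$.

A *corrected run* on $x$ is a vector obtained like $G^x\psi$, except that extra operators may be inserted. Each must have norm at most $1$, belong to some $\mathcal A_l$, and come after all the applied $G_j$ with $j\le l$.

**Lemma 11.** *Let $y$ be the expectation of a random corrected run on a random input $x$. Then the advantage on the distribution of $x$ is at most $\sqrt{2\,|1-\langle\psi,y\rangle|}$.*

*Proof.* By commutation, a corrected run equals $AG^x\psi$ for some $A\in\mathcal A_m$ of norm at most $1$. Let $\Pi=W_m^*\Pi_MW_m$, where $\Pi_M$ is the accepting measurement operator. It commutes with $\mathcal A_m$.

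Let $q_0$ and $q_1$ be the acceptance probabilities on $0$ and on the random input. Then $\|\sqrt\Pi\,y\|\le\mathbb E\|\sqrt\Pi\,G^x\psi\|\le\sqrt{q_1}$, and likewise $\|\sqrt{1-\Pi}\,y\|\le\sqrt{1-q_1}$. Therefore
$$|\langle\psi,y\rangle|\le\sqrt{q_0q_1}+\sqrt{(1-q_0)(1-q_1)}\le1-\tfrac12(q_0-q_1)^2.\qquad∎$$

For $2^b\le m$, put $l(j,b)=\min(j+2^b-1,m)$ and $\epsilon_{j,b}=\delta_{j,l(j,b)}$. We apply Uhlmann's theorem to $W_l\psi$ and $W_lG_j\psi$, with $l=l(j,b)$. It gives unitaries $U_{j,b}\in\mathcal A_{l(j,b)}$ such that
$$\|(U_{j,b}-G_j)\psi\|=\epsilon_{j,b}.\tag{1}$$
The distance $\delta_{j,l}$ is nonincreasing in $l$. So $\epsilon_{j,b}$ is nonincreasing in $b$, and the terms of $\mathcal I$ with first index $j$ sum to at least $2^b\epsilon_{j,b}^2$. Thus
$$\sum_j\epsilon_{j,b}^2\le2^{-b}\mathcal I.\tag{2}$$

*Proof of Lemma 9.* We would like to undo $G_j$ with $U_{j,B}^*$, which is the most accurate correction. This is allowed only when the next gap is long. We therefore use an unbiased estimator of $U_{j,B}$, of the kind introduced in [RG]. Define two elements of $\mathcal A_{l(j,a)}$:
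$$K_{j,a}=2^aU_{j,a}-\sum_{b<a}2^bU_{j,b},\qquad S_{j,a}=\sum_{b<a}2^{a+b}(U_{j,a}-U_{j,b})^*(U_{j,a}-U_{j,b}).$$
We have $\Pr(a=b)=\Pr(a>b)$ for $b<B$, and $\Pr(a=B)=2^{-B}$. Hence $\mathbb E_aK_{j,a}=U_{j,B}$.

If $K=\sum_bc_bU_b$, with unitaries $U_b$ and reals $c_b$ of sum $1$, then expanding gives
$$K^*K=1-\sum_{b<b'}c_bc_{b'}(U_b-U_{b'})^*(U_b-U_{b'}).$$
The coefficients of $K_{j,a}$ sum to $1$, and only the one of $U_{j,a}$ is positive. So $K_{j,a}^*K_{j,a}\le1+S_{j,a}$.

Write $K_r=K_{j_r,a_r}$ and $S_r=S_{j_r,a_r}$. Set $y_0=\psi$ and, as long as $j_r\le m$,
$$y_r=(1+S_r)^{-1}K_r^*\,G_{j_r}\,y_{r-1}.$$
We have $\|(1+S_r)^{-1/2}K_r^*\|\le1$ and $l(j_r,a_r)<j_{r+1}$, so the last $y_r$ is a corrected run. The same norm bound gives $\|y_r\|^2+\|\sqrt{S_r}\,y_r\|^2\le\|y_{r-1}\|^2$. Summing over $r$,
$$\sum_r\|\sqrt{S_r}\,y_r\|^2\le1.\tag{3}$$

By the definition of $y_r$,
$$\langle\psi,y_r\rangle-\langle\psi,y_{r-1}\rangle=\langle G_{j_r}^*K_r\psi-\psi,\ y_{r-1}\rangle-\langle\sqrt{S_r}\,\psi,\sqrt{S_r}\,y_r\rangle .$$
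The values $a_1,\dots,a_{r-1}$ determine $j_r$ and $y_{r-1}$. Given these values, the first term on the right has expectation of modulus at most $\epsilon_{j_r,B}$, by (1).

Let $y$ be the expectation of the last $y_r$. We sum over $r$, and use (3) and the Cauchy–Schwarz inequality. Each $j$ is visited at most once, and $a$ has probability at most $2^{-a}$. Therefore
$$|1-\langle\psi,y\rangle|\le\sum_j\epsilon_{j,B}+\Big(\sum_j\sum_{a\le B}2^{-a}\langle\psi,S_{j,a}\psi\rangle\Big)^{1/2}.$$
By (2), the first term is at most $\sqrt{m2^{-B}\mathcal I}\le\sqrt{2\mathcal I}$. By (1), $\|(U_{j,a}-U_{j,b})\psi\|\le2\epsilon_{j,b}$ for $b<a$. So the double sum is at most
$$4\sum_{b<a\le B}2^b\sum_j\epsilon_{j,b}^2\le2B(B+1)\mathcal I.$$
Hence $|1-\langle\psi,y\rangle|=O(\sqrt{\mathcal I}\log m)$, and Lemma 11 concludes. ∎

*Proof of Lemma 10.* Long gaps are now too rare, so we apply the corrections late. The error due to this delay is small because the averaged state moves slowly. Choose $B\ge1$ with $2^B=\Theta(\sqrt{m/\log m})$, and put
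$$\tilde G_j=U_{j,0}^*G_j,\quad R_{j,b}=U_{j,0}^*U_{j,b},\quad g_j=(\tilde G_j-1)\psi,\quad r_{j,b}=(R_{j,b}-1)\psi .$$
Then $r_{j,0}=0$ and $\|r_{j,b}-g_j\|=\epsilon_{j,b}$. In particular $g_j$ and all $r_{j,b}$ have norm at most $2\epsilon_{j,0}$.

We list unitaries in stages $t=1,\dots,m+2^B$, and attach a vector label to each. Stage $t$ consists of:

- $\tilde G_t$ with label $-g_t$, if $t\le m$;
- then, for each $j\in[m]$ and $1\le b\le B$ with $j+2^b-1=t$, the unitary $R_{j,b-1}$ with label $-r_{j,b-1}$, followed by $R_{j,b}^*$ with label $r_{j,b}$.

Let $H_1,H_2,\dots$ be the whole list, with labels $\xi_1,\xi_2,\dots$. Applying each $H_i$ independently with probability $1/2$ gives a corrected run on a uniform input. Its expectation $y$ is the last vector of the sequence $y_0=\psi$, $y_i=\frac12(1+H_i)y_{i-1}$.

Let $d_i=y_i-y_{i-1}$. The parallelogram law gives $\|y_i\|^2+\|d_i\|^2=\|y_{i-1}\|^2$, so $\sum_i\|d_i\|^2\le1$. Let $Y_t$ be the vector at the end of stage $t$, and let $D_t$ be the sum of $\|d_i\|$ over that stage. A stage has at most $2B+1$ steps, so
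$$\sum_tD_t^2\le2B+1.\tag{4}$$

Consider a step $i$ of stage $t$. We have $2\langle\psi,d_i\rangle=\langle(H_i^*-1)\psi,y_{i-1}\rangle$. This equals $\langle\xi_i,y_{i-1}\rangle$ for the steps $R^*_{j,b}$, and $\langle\xi_i,H_iy_{i-1}\rangle$ for the other steps. Both $y_{i-1}=y_i-d_i$ and $H_iy_{i-1}=y_i+d_i$ are within $D_t$ of $Y_t$. Hence
$$|2\langle\psi,d_i\rangle-\langle\xi_i,Y_t\rangle|\le\|\xi_i\|\,D_t.\tag{5}$$

Fix $j$ and let $t_b=j+2^b-1$. Summing by parts, the terms $\langle\xi_i,Y_t\rangle$ whose labels have first index $j$ add up to
$$\langle r_{j,B}-g_j,Y_{t_B}\rangle-\sum_{b<B}\langle r_{j,b}-g_j,\ Y_{t_{b+1}}-Y_{t_b}\rangle.$$
The modulus of this expression is at most
$$\epsilon_{j,B}+\sum_{b<B}\ \sum_{2^b\le o<2^{b+1}}\epsilon_{j,b}D_{j+o}.$$
The errors (5) for the same steps total at most $4\sum_{b\le B}\epsilon_{j,0}D_{t_b}$.

For each fixed offset $o$, (2) and (4) give $\sum_j\epsilon_{j,b}D_{j+o}\le\sqrt{2^{-b}(2B+1)\mathcal I}$. Summing over $j$, we get
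$$2|1-\langle\psi,y\rangle|\le\sqrt{m2^{-B}\mathcal I}+\sqrt{(2B+1)\mathcal I}\,\Big(\sum_{b<B}2^{b/2}+4(B+1)\Big)=O\big(\sqrt{\mathcal I}\,(m\log m)^{1/4}\big).$$
Lemma 11 concludes. ∎

## 4 Random-order streaming algorithm for $F_k$

We describe our algorithms on a large array of *cells*. Each cell is a quantum system that starts in a state $|0\rangle$. A step applies one channel to each cell separately. These channels may depend on the letter, its position, and a classical memory that evolves independently of the cells. The *load* is the expected number of cells that a measurement would find outside $|0\rangle$.

**Lemma 12.** *Consider an algorithm with $T$ steps on $C$ cells of dimension $d$. For every integer $W\ge1$, it has a simulation using $O(W\log(Cd))$ qubits besides the classical memory. On any input where the load never exceeds $W/6$, the final state of the simulation is correct within trace distance $O(T2^{-W/2})$.*

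*Proof.* Let $P$ project on the basis states with at most $W$ nonzero cells. Its range has dimension at most $(Cd+1)^W$. After each step, apply
$$\rho\mapsto P\rho P+\mathrm{tr}((1-P)\rho)\,|0\cdots0\rangle\langle0\cdots0|.$$
The combined step is a channel on the range of $P$, which we use as our memory.

In the original algorithm the cells are independent. By the Chernoff bound, each of its states satisfies $\mathrm{tr}((1-P)\rho)\le2^{-W}$. By gentle measurement, the added channel moves such a state by $O(2^{-W/2})$. These errors add up over the $T$ steps. ∎

### 4.1 One-way protocol for disjointness

We begin with a simple case, which is the usual hard instance for $F_k$.

**Proposition 13.** *Let $m\le n$ players hold subsets of $[n]$ of size $O(n/m)$. The sets are pairwise disjoint, except possibly for one item that belongs to all of them. Then the existence of that item can be decided with one message of $\tilde O(1+n/m^3)$ qubits from each player to the next.*

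*Proof.* Each item has one qubit. A player resets to $|0\rangle$ the qubits of the items outside its set, and rotates the others by $\pi/2m$. The qubit of a common item ends in $|1\rangle$. The load is at most $1+O(n/m)\sin^2(\pi/2m)$, so Lemma 12 applies.

Run $O(\log n)$ copies, and accept if some item is measured in $|1\rangle$ in all of them. An item that is not common has probability at most $1/2$ of this in each copy. ∎

### 4.2 One-pass algorithm for heavy items

In random order, a frequent item does not occur exactly once per block. A timer cannot be used to decide when to reset a cell, since restarting the timer would reveal that the cell is nonzero. We use a slow leak into a third state instead.

Each item of a given set $X\subseteq[n]$ has a cell with states $|0\rangle,|1\rangle,|2\rangle$. Let `Erase` be the channel with Kraus operators $|0\rangle\langle0|+|1\rangle\langle1|$ and $|0\rangle\langle2|$. For a failure probability $\beta\le1/2$, let $L=c\log(nN/\beta)$, where $c$ is a large constant. For a threshold $1\le h\le N$, cut the stream into blocks of length $\ell=\lceil8N\sqrt{L/h}\rceil$, and put $\omega=\pi/2\ell$.

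**Algorithm 1: Detect$(h)$**
```
For t = 1 to N
    In every cell, rotate |1> towards |2> by the angle ω      // leak
    If ℓ divides t: apply Erase to every cell                 // end of a block
    If w[t] is in X:
        Apply Erase to cell w[t]                              // interrupt the leak
        In cell w[t], rotate |0> towards |1> by the angle 1/h
Measure all cells and output the items found in state |1>
```

Call the stream *regular* if the following holds for $Y=X$, for each singleton $Y$, and for every interval $I$ of positions. The number of letters of $Y$ in $I$ lies between $\frac12F_1(Y)|I|/N-L$ and $2F_1(Y)|I|/N+L$. By the Chernoff bound for sampling without replacement, a random order is regular with probability at least $1-\beta/2$.

**Lemma 14.** *On a regular stream, Algorithm 1 has the following properties.*

1. *Each $i\in X$ with $h\le f_i<2h$ is output with probability at least $0.6$.*
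2. *The load is always $O\big(L^6(1+F_{5/2}(X)/h^{5/2})\big)$.*

*Proof.* Fix $i$. Its occurrences and the ends of blocks cut the stream into *pieces*. We may add an `Erase` just before the measurement, since it does not affect the output. At the start of a piece, the cell is supported on $|0\rangle,|1\rangle$. A piece of length $g\le\ell$, with its final `Erase`, then acts with Kraus operators
$$|0\rangle\langle0|+\cos(\omega g)\,|1\rangle\langle1|\qquad\text{and}\qquad\sin(\omega g)\,|0\rangle\langle1|.$$

(1) By regularity, each piece has length $g\le2LN/h+1\le3LN/h$. So $\sum g^2\le3LN^2/h$. Consider the branch that takes the first Kraus operator in every piece. Its operator differs in norm from the rotation by $f_i/h\in[1,2)$ by at most
$$\sum(1-\cos\omega g)\le\tfrac12\omega^2\sum g^2\le3\pi^2/512<0.06 .$$
Its final amplitude on $|1\rangle$ is therefore at least $\sin1-0.06>0.78$.

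(2) Let $\lambda=f_i\ell/N=O(f_i\sqrt{L/h})$. Item $i$ occurs at most $R=2\lambda+L$ times per block. Let $\eta^2$ be the probability that its cell is nonzero. The rotation at an occurrence increases $\eta$ by at most $1/h$, and the end of a piece multiplies $\eta$ by $\cos\omega g$.

A full block has at most $R+1$ pieces, whose angles $\omega g$ sum to $\pi/2$. Since $\cos\phi\le e^{-\phi^2/2}$ on $[0,\pi/2]$, the product of their cosines is at most $e^{-1/(R+1)}$. Adding the contributions of the current block and of all earlier ones,
$$\eta\le\frac Rh\Big(1+\sum_{q\ge0}e^{-q/(R+1)}\Big)=O(R^2/h).$$

If $\lambda\ge1$, then $R=O(L\lambda)$. As $\eta\le1$, we get
$$\eta^2=O\big(L^6\min(1,(f_i/h)^4)\big)=O\big(L^6(f_i/h)^{5/2}\big).$$

If $\lambda<1$, then $\eta^2=O(L^4/h^2)$. Moreover, a full block without $i$ resets the cell to $|0\rangle$. So only items that occur in the current or the previous block contribute. By regularity, there are $O(F_1(X)\sqrt{L/h}+L)$ such items in $X$.

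We add both cases and use $F_1(X)\le F_{5/2}(X)$. ∎

**Theorem 15.** *For every $\Gamma\ge1$, there is a one-pass quantum algorithm with space $\Gamma\cdot\mathrm{poly}(L)$ that outputs at most $\Gamma\cdot\mathrm{poly}(L)$ items. In random order, with probability at least $1-\beta$, its list contains every $i\in X$ with $f_i>0$ and $f_i^{5/2}\ge F_{5/2}(X)/\Gamma$.*

*Proof.* For each power of two $h\le N$, run $\lceil L\rceil$ copies of Algorithm 1. Simulate them by Lemma 12 with $W=O(L^6\Gamma)$.

Fix a regular stream and an item $i$ as in the statement, and take $h\le f_i<2h$. For this $h$ the load is at most $W/6$, by Lemma 14. So each copy independently outputs $i$ with probability at least $1/2$. A union bound over the items concludes. ∎

### 4.3 From heavy items to frequency moments

Theorem 3(1) now follows by subsampling, as in [IW]. We find the heavy items of each sample in a short prefix of the stream, and count them exactly in the remainder. The exponent $\kappa$ comes from the norm inequality
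$$F_{5/2}(X)\le n^{\kappa}F_k(X)^{5/(2k)}.\tag{6}$$
The full proof is in Appendix B.

## 5 Passes against space for PQ

### 5.1 Lower bound

With several passes, players use their registers again, so the corrections of Section 3 no longer commute with later steps. We need a cut-and-paste property that charges each message only for the new information it carries.

Alice and Bob hold bits $a$ and $b$, and share a pure state independent of these bits. They apply local unitaries that depend on their own bits, and send $r\ge1$ messages in total. Alice then rejects with some probability $q_{ab}$.

After $t$ messages, let $\alpha_t$ be the relative entropy of Bob's state on input $00$ with respect to his state on $10$. Let $\beta_t$ be the relative entropy of Alice's state on $00$ with respect to her state on $01$. Assume these are finite, and let
$$\Delta=\sum_t\big(\max(0,\alpha_t-\alpha_{t-1})+\max(0,\beta_t-\beta_{t-1})\big).$$

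**Lemma 16 (Quantum cut and paste).** $\sqrt{q_{11}}\le2\sqrt{q_{10}}+14\sqrt{r\Delta}$.

This lemma is close to the lower bound for AND of Yao and Zhou [YZ], who used a variational approach to prove the optimal $\Omega(n/r)$ bound for disjointness. We prove the form we need in Appendix A, using a variational formula in the style of Kosaki [Kos]. The instances and the grouping of players below follow [MMN, NT].

*Proof of the lower bound in Theorem 5.* Running a constant number of copies, we may assume that the error is $1/100$. Up to padding, $N=4m^2$. A *dummy pair* is $\mathtt{ins}(2m^2)\,\mathtt{ext}(2m^2)$.

For each $i\in[m]$, take $x_i\in\{0,1\}^m$, $l_i\in[m]$ and $z_i\in\{0,1\}$. Put $v_{i,j}=2(mi-j)+x_i[j]$. The stream is produced by players $A_1,B_1,\dots,A_m,B_m,C$, in this order.

- $A_i$ inserts $v_{i,m},\dots,v_{i,1}$.
- If $z_i=1$, then $B_i$ extracts $v_{i,1},\dots,v_{i,l_i-1}$ and $2(mi-l_i)$, and reinserts them in reverse order. In both cases it fills its $2m$ positions with dummy pairs.
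- $C$ extracts all the $v_{i,j}$ in decreasing order.

The stream is invalid exactly when $z_i=x_i[l_i]=1$ for some $i$. The same holds for Dyck(2), if each value is replaced by a parenthesis whose type is its parity.

Choose all the $l_i$ and the prefixes $x_i[1,l_i-1]$ uniformly, and make them public. In the *reference run*, every $x_i[l_i]$ is $0$, while the later bits of $x_i$ and the bits $z_i$ are uniform.

We purify this run. Each later bit of $x_i$ is an EPR pair shared by $A_i$ and $C$. Each $z_i$ is an EPR pair held by $B_i$, one half of which we call $Z_i$. These qubits are used only as controls. Each channel is replaced by a unitary, whose ancillas stay with the player who applies it.

Now choose $i$ uniformly. Alice simulates $A_1,B_1,\dots,B_{i-1},A_i$ and $C$, and Bob simulates the other players. They exchange $r=2p$ messages. They follow the reference run with two exceptions: if $a=1$ then Alice makes $x_i[l_i]$ uniform, and if $b=0$ then Bob sets $z_i=0$.

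We have $q_{10}\le0.01$ and $q_{11}\ge0.99/4$. Both $\alpha_t$ and $\beta_t$ compare a state with a mixture in which it has weight $1/2$, so they are finite. Lemma 16 gives $\Delta=\Omega(1/p)$ for every choice of $i$ and of the public values.

We now bound $\mathbb E\Delta$. Let $Z$ be a uniform bit, and let $\rho^0,\rho^1$ be the conditional states of $RM$, with average $\rho$. Then
$$\mathrm D(\rho^0_{RM}\|\rho_{RM})-\mathrm D(\rho^0_R\|\rho_R)\le2\,\mathrm I(Z:M|R).\tag{7}$$
Indeed, the right side is the sum of the left side and the analogous nonnegative term for $\rho^1$.

The quantity $\alpha$ can increase only when Bob receives $M$. Let $R$ denote his other registers. When $z_i=0$, the stream does not otherwise depend on $l_i$. We average (7) over $l_i$ and the prefix, so that $x_i$ becomes uniform. The expected increase is at most
$$\frac2m\sum_l\mathrm I(x_i[l]:M\mid R,x_i[1,l-1])=\frac2m\,\mathrm I(x_i:M|R)\le\frac{4s}m .$$

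The quantity $\beta$ can increase only when $B_m$ sends $M$ to $C$. Let $R_i$ be Alice's registers for the choice $i$, and let $R_{m+1}$ be the registers of all players. Then $R_{i+1}$ contains $R_i$ and $Z_i$. By (7) and strong subadditivity, the increase is at most
$$2\,\mathrm I(Z_i:M|R_i)\le2\big(\mathrm H(M|R_i)-\mathrm H(M|R_{i+1})\big).$$
These entropies are evaluated in the reference run, which does not depend on $i$. So the average over $i$ telescopes, and is at most $4s/m$.

Thus $\mathbb E\Delta\le8ps/m$, and $s=\Omega(m/p^2)$. ∎

### 5.2 Algorithm

Cut the stream into blocks of $\lceil\sqrt N\rceil$ letters. A classical controller maintains the smallest value extracted so far in the current block, and its position.

A *test* makes $O(1)$ passes and has $O(1)$ registers $r_1,r_2,\dots$. These are initially zero, and are taken modulo a prime $P$ with $10(N+U)<P\le20(N+U)$. At each letter the test updates the registers in order. It adds to $r_j$ a value that depends only on the pass, the position, the letter, the classical memory and $r_1,\dots,r_{j-1}$. The final registers determine whether the test succeeds or fails. A test is *local* if it runs within one block of one pass.

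The registers of a test can be cleared reversibly with $O(1)$ more forward passes. To clear $r_1,\dots,r_j$, first clear $r_1,\dots,r_{j-1}$. Then rerun the test on the first $j$ registers, subtracting from $r_j$ instead of adding. Finally clear $r_1,\dots,r_{j-1}$ again.

The next lemma is proved in Appendix B.

**Lemma 17.** *Using $O(\log(N+U))$ random bits, one can attach to each block $O(\sqrt N)$ local tests and one other test, with the following properties. If $w\in\mathrm{PQ}(U)$, all tests succeed. If $w\notin\mathrm{PQ}(U)$ and $w$ has as many insertions as extractions, some test fails with probability at least $0.9$.*

*Proof of the upper bound in Theorem 5.* For $p$ below a suitable constant, use the algorithm of [CCKM]. Otherwise, compare the numbers of insertions and extractions classically. Give each test a cell, made of a flag qubit and the registers. Perform $R=\Theta(p)$ rounds of $O(1)$ passes each. In each round, every cell does the following.

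1. When its test starts, rotate the flag by $\pi/2R$.
2. Run the test, controlled on the flag.
3. When the test ends, measure whether both the flag is $1$ and the test has succeeded. If so, reset the cell.
4. In the remaining passes, clear the registers, controlled on the flag.

The cell of a successful test is nonzero only between steps 1 and 3, and then with probability $O(1/p^2)$. Only $O(\sqrt N)$ tests are between these steps at any time. For a failing test, the measurement has a certain outcome, so the rotations add up and the flag ends in $|1\rangle$. The load is therefore at most $O(\sqrt N/p^2)$ plus the number of failing tests.

To control that number, run $O(\log N)$ copies. Copy $j$ keeps each test with probability $2^{-j}$, pairwise independently. If some test fails, then with constant probability some copy keeps exactly one failing test [VV].

Simulate each copy by Lemma 12 with $W=O(\sqrt N/p^2+\log N)$, assuming as we may that $p\le N$. Reject if any final flag is $1$. A constant number of parallel repetitions gives error $1/3$. ∎

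## References

- [AD] S. Aaronson, A. Drucker. Advice coins for classical and quantum computation. ICALP 2011.
- [AMOP] A. Andoni, A. McGregor, K. Onak, R. Panigrahy. Better bounds for frequency moments in random-order streams. arXiv:0808.2222.
- [AMS] N. Alon, Y. Matias, M. Szegedy. The space complexity of approximating the frequency moments. JCSS, 1999.
- [BDJ] A. Bouland, M. Ding, S. Jain. Exponential quantum space advantage in random data streams. arXiv:2610.03645.
- [BEGKN] M. Blum, W. Evans, P. Gemmell, S. Kannan, M. Naor. Checking the correctness of memories. Algorithmica, 1994.
- [BJKS] Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar. An information statistics approach to data stream and communication complexity. JCSS, 2004.
- [CCKM] A. Chakrabarti, G. Cormode, R. Kondapally, A. McGregor. Information cost tradeoffs for augmented index and streaming language recognition. arXiv:1004.3304.
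- [CKS] A. Chakrabarti, S. Khot, X. Sun. Near-optimal lower bounds on the multi-party communication complexity of set disjointness. CCC 2003.
- [DKG] R. Demkowicz-Dobrzański, J. Kołodyński, M. Guţă. The elusive Heisenberg limit in quantum-enhanced metrology. Nature Communications, 2012.
- [DLT] N. Duffield, C. Lund, M. Thorup. Learn more, sample less: control of volume and variance in network measurement. IEEE Trans. Inf. Theory, 2005.
- [FM] N. François, F. Magniez. Streaming complexity of checking priority queues. arXiv:1209.4971.
- [HM] Y. Hamoudi, F. Magniez. Quantum Chebyshev's inequality and applications. arXiv:1807.06456.
- [HRBPK] O. Hosten, M. Rakher, J. Barreiro, N. Peters, P. Kwiat. Counterfactual quantum computation through quantum interrogation. Nature, 2006.
- [IW] P. Indyk, D. Woodruff. Optimal approximations of the frequency moments of data streams. STOC 2005.
- [JN] R. Jain, A. Nayak. The space complexity of recognizing well-parenthesized expressions in the streaming model: the Index function revisited. arXiv:1004.3165.
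- [JRS] R. Jain, J. Radhakrishnan, P. Sen. A lower bound for bounded round quantum communication complexity of set disjointness. FOCS 2003.
- [Kos] H. Kosaki. Relative entropy of states: a variational expression. J. Operator Theory, 1986.
- [KPV] J. Kallaugher, O. Parekh, N. Voronova. Exponential quantum space advantage for approximating maximum directed cut in the streaming model. STOC 2024.
- [LZ] S. Lovett, J. Zhang. Streaming lower bounds and asymmetric set-disjointness. arXiv:2301.05658.
- [MMN] F. Magniez, C. Mathieu, A. Nayak. Recognizing well-parenthesized expressions in the streaming model. arXiv:0911.3291.
- [Mon] A. Montanaro. The quantum complexity of approximating the frequency moments. arXiv:1505.00113.
- [NT] A. Nayak, D. Touchette. Augmented Index and quantum streaming algorithms for DYCK(2). arXiv:1610.04937.
- [RG] C.-H. Rhee, P. Glynn. Unbiased estimation with square root convergence for SDE models. Operations Research, 2015.
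- [RS] O. Regev, L. Schiff. Impossibility of a quantum speed-up with a faulty oracle. ICALP 2008.
- [Vor] N. Voronova. Four ways to stream: exponential separations from random order and quantum memory. arXiv:2610.06727.
- [VV] L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. Theoretical Computer Science, 1986.
- [Wil] M. Wilde. *Quantum Information Theory*. Cambridge University Press, 2017.
- [YZ] P. Yao, Y. Zhou. Information potential: a variational approach to quantum information complexity. arXiv:2609.39328.

## A Deferred proof for the lower bounds

*Proof of Lemma 16.* For unit vectors $\phi_0,\phi_1$ on a system $AB$, and $0<\lambda<1$, define
$$E_\lambda(A)=\min_{T\text{ on }A}\ \lambda\|T\phi_0-\phi_1\|^2+(1-\lambda)\|T^*\phi_1-\phi_0\|^2 .$$
This is a real least-squares problem. Suppose that a register $M$ is moved from $B$ to $A$, and let $T,T'$ be minimizers before and after. By Pythagoras' theorem,
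$$E_\lambda(A)-E_\lambda(AM)\ge\lambda\|(T-T')\phi_0\|^2.\tag{8}$$
Taking $M$ trivial shows that $T\phi_0$ does not depend on the choice of minimizer.

Take Schmidt decompositions $\phi_0=\sum_i\sqrt{p_i}\,a_i\otimes u_i$ and $\phi_1=\sum_j\sqrt{q_j}\,b_j\otimes v_j$, and let $c_{ij}=\langle u_i,v_j\rangle$. Minimizing entry by entry gives the minimizer $T=\sum_{i,j} T_{ji}|b_j\rangle\langle a_i|$, where
$$T_{ji}=\frac{\sqrt{p_iq_j}\;c_{ij}}{\lambda p_i+(1-\lambda)q_j}=\int_0^\infty\sqrt{q_j}\,e^{-(1-\lambda)q_j\tau}\;c_{ij}\;\sqrt{p_i}\,e^{-\lambda p_i\tau}\,d\tau .$$
The matrix $(c_{ij})$ has norm at most $1$. Applying Cauchy–Schwarz to the integral gives $\|T\|\le1/(2\sqrt{\lambda(1-\lambda)})$. This is below $2$ for $\lambda\in[1/4,3/4]$.

Let $\rho_0,\rho_1$ be the reduced states on $B$, and assume that $\mathrm D(\rho_0\|\rho_1)$ is finite. Then $\sum_j|c_{ij}|^2=1$ for each $i$, so
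$$E_\lambda(A)=1-\sum_{i,j}\frac{|c_{ij}|^2\,p_iq_j}{\lambda p_i+(1-\lambda)q_j}=\lambda\sum_{i,j}\frac{|c_{ij}|^2\,p_i(p_i-q_j)}{\lambda p_i+(1-\lambda)q_j}.$$
It follows that
$$\int_0^1E_\lambda(A)\,\frac{d\lambda}\lambda=\sum_{i,j}|c_{ij}|^2p_i\ln\frac{p_i}{q_j}=\ln2\cdot\mathrm D(\rho_0\|\rho_1).\tag{9}$$

Now let $\psi^{ab}$ be the current state of the protocol. Let $E^A_\lambda$ and $T$ be the value and the minimizer for the pair $(\psi^{00},\psi^{10})$, over Alice's registers. Let $E^B_\lambda$ and $S$ be those for $(\psi^{00},\psi^{01})$, over Bob's registers.

Both $\alpha$ and $\beta$ start at $0$ and stay nonnegative, so their absolute changes sum to at most $2\Delta$. By (8), each message moves $E^A_\lambda$ in a direction that does not depend on $\lambda$, and likewise $E^B_\lambda$. We have $\int_{1/4}^{3/4}d\lambda/\lambda>1$. So by (9), there is $\lambda\in[1/4,3/4]$ for which the absolute changes of $E_\lambda^A$ and $E_\lambda^B$ sum to at most $2\Delta$. Fix this $\lambda$.

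We follow the distance $\|\psi^{11}-(T\otimes S)\psi^{00}\|$. It does not depend on the choice of minimizers, and it is initially $0$.

When Alice applies a unitary $V_a$, the minimizers become $V_1TV_0^*$ and $S$. The distance and both values $E_\lambda^A,E_\lambda^B$ are unchanged. The same holds for Bob's unitaries.

When Alice sends a message, let $T',S'$ be the new minimizers. Both $T$ and $T'$ commute with $S$, so
$$TS-T'S'=S(T-T')+T'(S-S').$$
Let $e$ and $e'$ be the absolute changes of $E^A_\lambda$ and $E^B_\lambda$ at this message. By (8) and the norm bound, the distance changes by at most $4(\sqrt e+\sqrt{e'})$. Bob's messages are symmetric. By Cauchy–Schwarz, the final distance is at most $4\sqrt{2r\cdot2\Delta}=8\sqrt{r\Delta}$.

At the end $E_\lambda^A\le2\Delta$, so $\|T\psi^{00}-\psi^{10}\|\le\sqrt{8\Delta}$. Alice's measurement commutes with $S$. Hence
$$\sqrt{q_{11}}\le8\sqrt{r\Delta}+\|S\|\big(\sqrt{q_{10}}+\sqrt{8\Delta}\big)\le2\sqrt{q_{10}}+14\sqrt{r\Delta}.\qquad∎$$

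## B Deferred proofs for the algorithms

*Proof of Theorem 3(1).* It suffices to obtain relative error $O(\varepsilon)$ for small $\varepsilon$. We may assume $\varepsilon N\ge2$, since otherwise we can store the stream. Write $F=F_k$, and let $\gamma>0$ be a small constant. Let $Q$ be the least power of two above $nN^k/\varepsilon$. Draw pairwise independent $u_1,\dots,u_n$, uniform in $\{1/Q,2/Q,\dots,1\}$.

*The estimator.* We use threshold sampling [DLT]. For a power of two $1\le G\le N^k$ and a vector $g\ge0$, put $\tau_G=\gamma\varepsilon^2G$ and
$$Z_G(g)=\sum_{i:\ g_i^k\ge u_i\tau_G}\max(g_i^k,\tau_G).$$
This is nondecreasing in $g$. Its mean lies between $\sum_ig_i^k-\varepsilon$ and $\sum_ig_i^k$, and its variance is at most $\tau_G\sum_ig_i^k$.

Let $G_0$ be the power of two in $(F/2,F]$. By Chebyshev's inequality, the following hold together with probability $1-O(\gamma)$.

- For all $G\ge4F$, we have $Z_G(f)<G/2$. The failure probabilities are at most $16\gamma F/G$, which form a geometric series.
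- For the at most three values $G_0\le G<4F$, both $Z_G(f)$ and $Z_G((1-4\varepsilon)f)$ are $(1\pm O(\varepsilon))F$.

Call $i$ *relevant* if $f_i^k\ge u_i\tau_{G_0}$. Suppose that we have a vector $\hat f\le f$ with $\hat f_i\ge(1-4\varepsilon)f_i$ for every relevant $i$. Then $Z_G((1-4\varepsilon)f)\le Z_G(\hat f)\le Z_G(f)$ for all $G\ge G_0$. We output $Z_G(\hat f)$ for the largest $G$ such that $Z_G(\hat f)\ge G/2$. That $G$ lies in $[G_0,4F)$, so the output is accurate.

*Computing $\hat f$.* For $0\le j\le\log Q$, let $X_j=\{i:u_i\le2^{-j}\}$. Put $\Phi=4(1+\log Q)/(\gamma\varepsilon)^2$, and define $L$ with $\beta=\gamma/(1+\log Q)$. For each $j$ we do two things.

- We count exactly the first $\lceil\Phi(4L/\varepsilon)^k\rceil$ distinct items of $X_j$ that appear.
- We run the algorithm of Theorem 15 for $X_j$ on the first $\lceil\varepsilon N\rceil$ letters, with $\Gamma=n^\kappa\Phi^{5/(2k)}(4/\varepsilon)^{5/2}$. We then count the listed items in the rest of the stream.

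Let $\hat f_i$ be the largest counter for $i$, or $0$ if there is none. Clearly $\hat f\le f$, and the space is as claimed.

By Markov's inequality, with probability at least $1-\gamma$ we have $F_k(X_j)\le(1+\log Q)2^{-j}F/\gamma$ for all $j$. Let $i$ be relevant, and choose $j$ with $2^{-j-1}<u_i\le2^{-j}$. Then $f_i^k\ge2^{-j-2}\gamma\varepsilon^2F$, and so $F_k(X_j)\le\Phi f_i^k$.

If $f_i\le4L/\varepsilon$, then at most $F_k(X_j)\le\Phi(4L/\varepsilon)^k$ distinct items of $X_j$ appear. So $i$ is counted exactly.

Otherwise, on a regular stream, $i$ occurs between $\varepsilon f_i/4$ and $4\varepsilon f_i$ times in the prefix. By (6), it satisfies the condition of Theorem 15 in that prefix. The prefix is in random order given its multiset. So, except with probability $O(\gamma)$, all such items are listed, and they satisfy $\hat f_i\ge(1-4\varepsilon)f_i$.

The total failure probability is $O(\gamma)$, which is below $0.01$ for small $\gamma$. ∎

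*Proof of Lemma 17.* Let $c_t(a)$ be the number of insertions of $a$ minus the number of its extractions, up to time $t$. A *checkpoint* for $a$ is a position where a value smaller than $a$ is extracted. A stream with as many insertions as extractions is valid if and only if every $c_t(a)$ is nonnegative and vanishes at the checkpoints for $a$.

Choose a uniform $\zeta$ modulo $P$. Choose also a pairwise independent hash function from values to $O(\sqrt N)$ buckets, with at least $10\lceil\sqrt N\rceil$ buckets. Each block has the following tests.

1. *One test for the block.* In a first pass, it copies from the controller the smallest extraction $\mu$ of the block and its position $\tau$. Both are $0$ if there is no extraction. In a second pass, it computes the fingerprint $\sum_{a>\mu}c_\tau(a)\zeta^a$. It also maintains $c_t(\mu)$, and counts the times at which this is negative. It fails if the fingerprint or this count is nonzero.

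2. *One local test per position $u$.* If $w[u]=\mathtt{ins}(a)$, it stores $a+1$ and maintains $c_t(a)-c_{u-1}(a)$. It counts the later checkpoints for $a$ in the block at which this difference is positive. It fails if there is one.

3. *One local test per bucket.* It has five registers:
   - $r_1$ counts the letters of the block whose value is in the bucket;
   - $r_2$ receives $a+1$, where $a$ is the first such value;
   - $r_3$ receives $1$ at that moment if the controller reports an earlier checkpoint for $a$ in the block, and $1$ at each later checkpoint;
   - $r_4$ adds up the changes of $c_t(a)$ made while $r_3>0$;
   - $r_5$ counts the times at which $r_4$ is negative.

   It fails if $r_5\neq0$. This means that $c_t(a)$ drops below its value at the first checkpoint of the block, at some later time in the block.

All tests succeed on a valid stream. On an invalid one, some block contains either an extraction of some $a$ with $c_t(a)<0$, or a checkpoint for $a$ with $c_t(a)\ne0$. In that block, $a\ge\mu$.

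If $a=\mu$, the block has no checkpoint for $a$. We are then in the first case, and test 1 fails. If $a>\mu$ and $c_\tau(a)\ne0$, the fingerprint is a nonzero polynomial in $\zeta$ of degree at most $U$. So test 1 fails with probability at least $0.9$.

In the remaining case, $\tau$ is a checkpoint for $a$ with $c_\tau(a)=0$. Comparing $t$ with $\tau$, we find in the block a checkpoint $t'$ and a time $t''$ with $c_{t''}(a)<c_{t'}(a)$.

If some such pair has $t''<t'$, then test 2 fails at the first insertion of $a$ after $t''$. Otherwise $t''>t'$, and $c_{t'}(a)$ is at most the count at the first checkpoint of the block. Then test 3 fails for the bucket of $a$, provided that no other value of the block is in this bucket. This holds with probability at least $0.9$. ∎
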